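# Expanders and mean curvature flows out of a double cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a rotationally symmetric double cone in $\mathbb R^{n+1}$, $n\ge2$, is the asymptotic cone of at most two connected self-expanders of mean curvature flow. Wide cones have exactly two, cones on a smooth critical curve have exactly one, and narrow cones have none. This confirms the picture suggested by the 1995 computations of Angenent, Chopp and Ilmanen, in every dimension and without assuming that the two nappes have the same aperture.

We then find all smooth mean curvature flows out of a double cone, self-similar or not. Up to parabolic rescaling there are five, three or one of them.

## 1. Introduction and main results

The double cone is the standard example of non-uniqueness in mean curvature flow. This paper determines the exact extent of that non-uniqueness among smooth solutions. We do two things:

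(i) we count the self-expanders asymptotic to each double cone and find the Morse indices of the connected ones;

(ii) we list all smooth flows that emerge from each double cone.

Our approach is modelled on the classification of $\mathrm{Sp}(2)$-invariant expanders in $G_2$ Laplacian flow by Haskins, Juneman and Nordström [HJN].

### 1.1 Mean curvature flow and its expanders

A properly embedded hypersurface $\Sigma\subset\mathbb R^{n+1}$ is an *expander* if $\vec H=\frac12X^\perp$, so that $\sqrt t\,\Sigma$ moves by mean curvature. Expanders are the critical points of $\int e^{|X|^2/4}$. Stability and index will refer to compactly supported variations of this functional.

Write $X=(x,y)\in\mathbb R\times\mathbb R^n$ and $r=|y|$. For $\beta_\pm>0$ consider the *double cone*
$$C=\{x=\beta_+r\}\cup\{x=-\beta_-r\}.$$
It is determined by its *total slope* $\ell=\beta_++\beta_-$ and its *ratio* $\rho=\beta_+/\beta_-$.

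A *smooth flow out of $C$* is a smooth proper family of embeddings of a fixed manifold, with images $\Sigma_t$ for $0<t<T$, that moves by mean curvature and converges to $C$ as $t\to0$. The convergence is as Radon measures and smoothly away from the vertex. An expander $\Sigma$ is *asymptotic to $C$* if $\sqrt t\,\Sigma$ is such a flow. The following result reduces both of our problems to cohomogeneity one.

**Theorem** (L. Chen [C1])**.** *Every smooth flow out of a double cone is invariant under rotations about its axis.*

### 1.2 Connected expanders and their asymptotic cones

Each nappe of $C$ is the asymptotic cone of an expanding entire graph [EH1], so there is always a disconnected expander. For $\rho=1$, Angenent, Chopp and Ilmanen [ACI] showed that connected expanders appear once the aperture reaches a critical value. In $\mathbb R^3$ they computed the critical half-angle to be about $66.04^\circ$.

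Their computations suggest that every wider cone has exactly two connected expanders. Helmensdorfer [H] proved that there are at least two. Lower bounds of this kind now have a general explanation in the degree theory and the mountain-pass theorem of Bernstein and Wang [BW1, BW2]. These methods give no upper bound, and to our knowledge the exact number has remained open, even for symmetric cones in $\mathbb R^3$. The corresponding question for shrinkers, the uniqueness of Angenent's torus, has recently been answered [D, PW].

**Theorem A.** *For each $n\ge2$ there is a smooth function $\ell_*:\mathbb R_{>0}\to\mathbb R_{>0}$ with the following properties. Every double cone has exactly one disconnected expander. Furthermore:*

1. *A cone with $\ell<\ell_*(\rho)$ has exactly two connected expanders. One is stable and the other has index one.*
2. *A cone with $\ell=\ell_*(\rho)$ has exactly one connected expander, and it is stable.*
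3. *A cone with $\ell>\ell_*(\rho)$ has no connected expander.*

*The cones in (2) form the graph of a strictly decreasing function in the $(\beta_-,\beta_+)$-plane. Finally,*
$$\ell_*(\rho)<\frac{2\pi}{3\sqrt3\,(n-1)},$$
*and the quotient of the two sides tends to $1$ as $n\to\infty$, uniformly in $\rho$.*

We call the three kinds of cone *wide*, *critical* and *narrow*.

The connected expanders whose cones have a given ratio $\rho$ turn out to form a single smooth family, parametrised by the neck radius $a=\min r\in\mathbb R_{>0}$. Define the *asymptotic limit map* $\mathcal L_\rho$ by letting $\mathcal L_\rho(a)$ be the total slope of the asymptotic cone. The count in Theorem A comes from the next result.

**Theorem B.** *The map $\mathcal L_\rho$ is smooth and tends to $0$ as $a\to0$ and as $a\to\infty$. It has exactly one critical point $a_*$. This is a nondegenerate maximum, and $a_*<\sqrt{n-1}$.*

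### 1.3 Flows that are not self-similar

Chen [C2] and Bernstein, Chen and Wang [BCW] constructed non-self-similar flows out of cones, starting from unstable expanders. Theorem B lets us complete the list for double cones. We identify flows that agree for small $t$.

**Theorem C.** *Up to parabolic rescaling, the smooth flows out of a double cone are as follows.*

1. *A wide cone has five. Three are self-similar. For the other two, $t^{-1/2}\Sigma_t$ moves monotonically away from the unstable expander, one on each side.*
2. *A critical cone has three. Two are self-similar. For the third, $t^{-1/2}\Sigma_t$ moves monotonically from the connected expander towards the axis.*
3. *A narrow cone has only the disconnected self-similar flow.*

### 1.4 Structure of the paper

*Comparison and monotone quantities.* Two devices control the asymptotic limit map in [HJN]. The first compares solutions at equal values of a monotone variable, and uses the expansion at infinity to make the resulting inequality between cones strict. The second is a weighted monotone quantity that relates the centre of a soliton to its end. After setting up the equations in Section 2, we carry these devices over to our problem in Sections 3 and 4.

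*The fold.* The map in [HJN] is monotone. Ours is monotone in the axial position of the neck, but must turn around as the neck radius varies. To count solutions we show that every turning point turns the same way, a strategy familiar from semilinear equations [KLO]. The main new ingredient is Proposition 4.6, which derives a pointwise curvature inequality from the monotone quantities. Theorems A and B are proved in Section 5.

*General flows.* In Section 6 an intersection argument shows that any two connected flows out of the same cone are ordered. Together with Theorem B this gives Theorem C.

### 1.5 Further questions

**Question 1.** Are there still at most two connected rotationally invariant expanders when both nappes lie in the same half-space? Our estimates use that the profile curve crosses $x=0$.

**Question 2.** Are all turning points nondegenerate for $O(p)\times O(q)$-invariant expanders [I, S]? There the limit map can oscillate infinitely often, and the relevant Jacobi fields change sign.

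## 2. The expander equations

### 2.1 Profile curves

Put
$$m=n-1\ge1,\qquad \mu=\frac mr+\frac r2,\qquad w_0=r^me^{r^2/4},\qquad w=w_0\,e^{x^2/4}.$$
A rotationally invariant hypersurface is generated by a curve $(x,r)$, which we parametrise by arclength $s$. Primes denote $d/ds$. The expander equation is
$$x'=\cos\theta,\qquad r'=\sin\theta,\qquad \kappa:=\theta'=\mu\cos\theta-\tfrac12x\sin\theta. \tag{2.1}$$
We use the unit normal $\nu=(-\sin\theta,\cos\theta)$, and note that $w'/w=\mu\sin\theta+\frac12x\cos\theta$.

Where $\sin\theta>0$ the curve is a graph $x=u(r)$, with
$$u_{rr}=(1+u_r^2)\left(\tfrac12u-\mu u_r\right). \tag{2.2}$$
A variation $v$ of $u$ through solutions has normal component $\psi=-v\sin\theta$. It satisfies $(\sin^2\theta\,v_r)_r+\mu v_r=\frac12v$, or equivalently
$$(w\sin^2\theta\;v')'=\tfrac12w\sin^2\theta\;v. \tag{2.3}$$

**Remark 2.4.** A solution of (2.3) has no positive local maximum and no negative local minimum. A nontrivial solution therefore has at most one zero, and has none if it tends to $0$ as $r\to\infty$.

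**Lemma 2.5.** *On a solution of (2.1), every critical point of $r$ is a nondegenerate minimum. If $x$ takes both signs, then $\cos\theta$ never vanishes.*

*Proof.* Where $r'=0$ we have $r''=\mu>0$. Where $x'=0$ we have $x''=x/2$, and $x\neq0$ there unless the curve is the line $x=0$. So a critical point of $x$ is a strict local minimum of $|x|$. From it $|x|$ increases in both directions without meeting another critical point, and $x$ cannot change sign. ∎

For $b\in\mathbb R$ and $a>0$, let $\gamma_{b,a}$ be the solution with $(x,r,\theta)=(b,a,0)$ at $s=0$. We call this point its *neck*. By Lemma 2.5 the *right branch* $s>0$ is a graph $x=u(r;b,a)$. By reflection the *left branch* is $x=-u(r;-b,a)$.

### 2.2 Geodesic reformulation

As in Angenent's treatment of shrinkers [A2], solutions of (2.1) are the geodesics of a conformal metric, here $\tilde g=w^2(dx^2+dr^2)$. Let $d\sigma=w\,ds$ be its arclength. Let $K=-w^{-2}\Delta\log w$ be its Gauss curvature, and $K_\nu$ the derivative of $K$ along the $\tilde g$-unit normal $\nu/w$. Since $\partial_\nu\log w=\kappa$,
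$$K=\frac{m-r^2}{r^2w^2},\qquad K_\nu=-\frac2{w^3}\left(\frac{m\cos\theta}{r^3}+\frac{m-r^2}{r^2}\,\kappa\right). \tag{2.6}$$

**Lemma 2.7.** *Write a smooth family of geodesics $\gamma_\epsilon$ locally as graphs $h=\epsilon J+\frac12\epsilon^2J_2+O(\epsilon^3)$ in Fermi coordinates $(\sigma,h)$ about $\gamma_0$. Then*
$$J_{\sigma\sigma}+KJ=0,\qquad (J_2)_{\sigma\sigma}+KJ_2=-K_\nu J^2.$$

*Proof.* We have $\tilde g=dh^2+G^2d\sigma^2$ with $G=1-\frac12Kh^2-\frac16K_\nu h^3+O(h^4)$. A geodesic graph satisfies
$$h_{\sigma\sigma}=GG_h+\frac{2G_h}Gh_\sigma^2+\frac{G_\sigma}Gh_\sigma=-Kh-\tfrac12K_\nu h^2+O(\epsilon^3).$$
Now compare powers of $\epsilon$. ∎

Here $J=w\psi$, where $\psi$ is the Euclidean normal component of the variation.

## 3. Asymptotically conical ends

### 3.1 Expansion at infinity

**Proposition 3.1.** *Every solution of (2.2) extends to all larger $r$, and for some $\beta\in\mathbb R$ it satisfies*
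$$u=\beta r+O(r^{-1}),\qquad u_r=\beta+O(r^{-2}).$$
*In a smooth family of solutions $\beta$ is smooth. The expansions are locally uniform in the parameters and can be differentiated with respect to them.*

*Proof.* Put $\eta=u/r$ and $p=u_r$. Then
$$\eta_r=\frac{p-\eta}r,\qquad p_r=(1+p^2)\left(\frac r2(\eta-p)-\frac{mp}r\right).$$
Hence $\max(|\eta|,|p|)$ is non-increasing, and the solution extends. The function $\Lambda=r(p-\eta)$ satisfies
$$\eta_r=r^{-2}\Lambda,\qquad \Lambda_r=-(1+p^2)\left(\tfrac12r\Lambda+mp\right).$$
Variation of constants gives $\Lambda=O(r^{-1})$. So $\eta_r=O(r^{-3})$, and the expansions follow.

We show by induction that all parameter derivatives of $\eta$ and $r\Lambda$ are bounded. Let $(\dot\eta,\dot\Lambda)$ be a derivative of the next order. Since $\Lambda_r$ is a polynomial in $r\Lambda$ and $p=\eta+\Lambda/r$,
$$\dot\eta_r=r^{-2}\dot\Lambda,\qquad \dot\Lambda_r=-\left(\tfrac12(1+p^2)r+O(r^{-1})\right)\dot\Lambda+O(1+|\dot\eta|).$$
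Let $E(r)$ be the supremum of $1+|\dot\eta|$ up to $r$. Then $\dot\Lambda=O(E/r)$ and $\dot\eta_r=O(E/r^3)$, so $E$ is bounded by Grönwall's inequality. This completes the induction, and shows that $\dot\eta$ converges at rate $r^{-2}$, locally uniformly in the parameters. ∎

### 3.2 An $r$-for-$r$ comparison

Let $\beta(b,a)$ be the asymptotic slope of $u(\cdot\,;b,a)$.

**Proposition 3.2.** *We have $\partial_b\beta>0$ everywhere.*

*Proof.* The function $v_b=\partial_bu$ solves (2.3). In terms of derivatives at fixed $s$, it equals $\partial_bx-\cot\theta\,\partial_br$. Since $\partial_br=O(s^2)$ and $\theta'(0)>0$, it extends smoothly to $s=0$ with value $1$. Integrating (2.3) from $s=0$ shows that $v_b$ increases for as long as it is positive, so $v_b\ge1$. But $v_b=r\,\partial_b\beta+O(r^{-1})$, which forces $\partial_b\beta>0$. ∎

**Definition 3.3.** The curve $\gamma_{b,a}$ is *admissible* if $\beta_+=\beta(b,a)$ and $\beta_-=\beta(-b,a)$ are both positive.

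By Lemma 2.5, an admissible curve has $|\theta|<\pi/2$ and is an entire graph $r=f(x)$. It generates a connected expander asymptotic to the cone with slopes $\beta_\pm$.

**Corollary 3.4.** *Every connected expander asymptotic to a double cone $C$ is generated by an admissible curve. There is exactly one disconnected expander $D=D_+\cup D_-$ asymptotic to $C$.*

*Proof.* By Chen's theorem the expander is rotationally invariant. It has two ends. It has no compact component, since $\vec H\cdot X<0$ at a farthest point from the origin. So it is either an annulus, whose profile is admissible, or a pair of discs.

By Lemma 2.5 each disc is an entire graph $x=u(y)$, and it solves $g^{ij}u_{ij}+\frac12(y\cdot\nabla u-u)=0$. Such a graph exists for every slope [EH1]. The difference of two with the same slope tends to $0$ by Proposition 3.1, so it vanishes by the maximum principle. The maximum principle also gives $\pm x>0$ on $D_\pm$, so the two discs are disjoint. ∎

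## 4. Monotonicity and bounds on slope

Throughout this section $\gamma_{b,a}$ is admissible, and $s_0$ is the unique parameter at which $x=0$.

### 4.1 Monotone quantities

Define
$$A=w\cos\theta>0,\qquad B=w\kappa,\qquad N=A+rB,\qquad g(r)=\frac{2r}{(2m+r^2)^{3/2}}.$$
The function $g$ increases to its maximum $g(\sqrt m)=2/(3\sqrt3\,m)$ and then decreases to $0$.

**Lemma 4.1.** *These quantities satisfy*
$$A'=\tfrac12wx,\qquad B'=-\frac{mA\sin\theta}{r^2},\qquad N'=\tfrac12A\,(x\cos\theta+r\sin\theta), \tag{4.2}$$
$$\left(\frac x{\sqrt{2m+r^2}}\right)'=g(r)\,\kappa,\qquad (w_0\cos\theta)'=\tfrac12w_0\,x\sin^2\theta. \tag{4.3}$$

*Proof.* Differentiating (2.1) gives $\kappa'=-mr^{-2}\sin\theta\cos\theta-\kappa\,w'/w$, which is the formula for $B'$. The others follow by differentiating and substituting (2.1) for $\kappa$. ∎

**Corollary 4.4.**

1. *The set $\{\kappa>0\}$ is an interval containing the neck.*
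2. *The total slope is $\ell=\int g(r)\kappa\,ds$. Both $\ell$ and $|x|/\sqrt{2m+r^2}$ are less than $2\pi/(3\sqrt3\,m)$.*
3. *On either branch, $\cos\theta\le(a/r)^m+m^{-2}r\sqrt{2m+r^2}$.*

*Proof.* The quantity $B$ is positive at the neck and decreases outwards along both branches, which proves (1). Since $|\theta|<\pi/2$, it follows that $\int\max(\kappa,0)\,ds\le\pi$. For (2), integrate the first identity in (4.3) over the whole curve, and from $s_0$.

The second identity in (4.3) gives $|\partial_r(w_0\cos\theta)|\le\frac12w_0|x|$. Integrating from the neck, and using (2) and $\int_0^rw_0\le rw_0/(m+1)$, gives (3). ∎

**Lemma 4.5.** *We have $-rx\tan\theta<2$ everywhere.*

*Proof.* By reflection assume $b\ge0$, so that $s_0\le0$. The function $\xi=-x\tan\theta$ is positive only for $s_0<s<0$. On that arc, regarded as a graph over $r$, equation (2.2) gives
$$\xi_r=-1+\frac{\mu\xi+\frac12\xi^2}{\sin^2\theta}>-1+\tfrac12r\xi.$$
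If $r\xi\ge2$ at some point, then $\xi$ keeps increasing with $r$. This is impossible, because $\xi=0$ at $s_0$. ∎

### 4.2 A curvature inequality

**Proposition 4.6.** *If $a<\sqrt m$, there is a constant $c>0$ such that $-K_\nu>2cK$ along the whole curve.*

*Proof.* Where $r=\sqrt m$ we have $K=0$ and $K_\nu<0$. Elsewhere (2.6) gives $-K_\nu=2KF$, where
$$F=\frac1{w^2}\left(B+\frac{mA}{r(m-r^2)}\right).$$
So we need $F>c$ where $r<\sqrt m$, and $F<c$ where $r>\sqrt m$.

By reflection assume $s_0\le0$. Let $I$ be the compact arc $\{r\le\sqrt m\}$, and set
$$A_*=\min_IA,\qquad W=w_0(\sqrt m)^2,\qquad c=\frac{2\sqrt m\,A_*}{3W}.$$
We use the following form of (2.1):
$$B-\frac{mA}r=\frac A2\,(r-x\tan\theta). \tag{4.7}$$

*Points with $r^2=m-z$, $z>0$.* By (4.2), $N$ decreases for $s\le s_0$ and increases for $s\ge0$. Its minimum over $I$ is therefore attained in $I\cap[s_0,0]$. There $x\tan\theta\le0$, so $N\ge(m+1)A$ by (4.7). Hence $N\ge(m+1)A_*$ on all of $I$, and
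$$w^2F=\frac1r\left(N+\frac{r^2A}z\right)\ge\frac{mA_*}r\left(1+\frac1z\right)\ge\sqrt m\,A_*\left(1+\frac1z\right).$$
Corollary 4.4(2) gives $\frac12x^2<2\pi^2/9<\log9$ on $I$. Thus
$$w^2<9W(1-z/m)^me^{-z/2}\le9We^{-3z/2}.$$
Finally, using $e^{3z/2}\ge1+\frac32z+\frac98z^2$ and then $z^2\ge z-\frac14$,
$$\left(1+\frac1z\right)e^{3z/2}\ge\frac1z+\frac{15z}4+\frac{71}{32}\ge\sqrt{15}+\frac{71}{32}>6.$$
Together these give $F>c$.

*Points with $r^2=m+z$, $z>0$.* Fix such a point $P$ and call its radius $R$. On the arc $I_R=\{r\le R\}$ consider
$$Q=B-\frac{mA}r+kA,\qquad\text{where }k=\frac mR\left(1-\frac1z\right).$$
Then $Q(P)=w^2F(P)$. By (4.2), $Q'=(k-m/r)A'$, and $k<m/r$ on $I_R$. Since $A'$ has the sign of $s-s_0$, the function $Q$ is largest at the point of $I_R$ where $A$ is smallest. At that point $A\le A_*$, and either $x=0$ or $r=R$. In both cases $\frac12(r-x\tan\theta)\le R/2+1/R$, by Lemma 4.5.

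Now, since $m\ge1$,
$$k+\frac R2+\frac1R=\frac mR\left(\frac32-\frac1z+\frac{z+2}{2m}\right)\le\frac mR\left(\frac52+\frac z2-\frac1z\right).$$
Using $(1+z)e^{z/2}\ge1+\frac32z+\frac58z^2$ and then $z^2\ge2z-1$,
$$\frac23(1+z)e^{z/2}-\left(\frac52+\frac z2-\frac1z\right)\ge\frac{4z}3+\frac1z-\frac94\ge\frac4{\sqrt3}-\frac94>0.$$
It follows from (4.7) that $w^2F<\frac23\sqrt m\,A_*(1+z)e^{z/2}$ at $P$. On the other hand, at $P$ we have
$$w^2\ge W(1+z/m)^me^{z/2}\ge W(1+z)e^{z/2}.$$
Hence $F(P)<c$. ∎

## 5. Asymptotic cones of connected expanders

### 5.1 The map $\mathcal L_\rho$ and its limits

**Lemma 5.1.** *For all $\rho,a>0$ there is a unique $b$ such that $\gamma_{b,a}$ is admissible with ratio $\rho$. It depends smoothly on $(\rho,a)$.*

*Proof.* By Lemma 2.5, $u(\cdot\,;0,a)$ is positive and increasing, so $\beta(0,a)>0$ by Proposition 3.1. By Proposition 3.2 the admissible values of $b$ form an interval $(-b_0,b_0)$. It is bounded by Corollary 4.4(2), so $\beta(-b_0,a)=0<\beta(b_0,a)$. On this interval $\beta(b,a)/\beta(-b,a)$ has positive derivative and runs from $0$ to $\infty$. ∎

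So $\mathcal L_\rho$ is well defined and smooth. For fixed $\rho$ we write the corresponding curves as $r=f_a(x)$. If $\rho=1$ then $b=0$, so expanders inherit the reflection symmetry of a symmetric cone.

**Lemma 5.2.** *$\mathcal L_\rho(a)\to0$ as $a\to0$ and as $a\to\infty$, uniformly in $\rho$.*

*Proof.* For $a\ge\sqrt m$, Corollary 4.4 gives $\mathcal L_\rho(a)\le\pi g(a)$, which tends to $0$.

Let $\varphi_\pm(r)=\frac\pi2-|\theta|$ on the two branches, so that $\varphi_\pm\le\frac\pi2\cos\theta$. For $a<\delta<\sqrt m$, parts (1) and (2) of Corollary 4.4 give
$$\mathcal L_\rho(a)\le\pi g(\delta)+g(\sqrt m)\big(\varphi_+(\delta)+\varphi_-(\delta)\big).$$
By part (3), the upper limit of the right-hand side as $a\to0$ is $O(\delta)$. Now let $\delta\to0$. ∎

### 5.2 Every critical point is a maximum

Fix $\rho$ and let a dot denote $d/da$ along the family $f_a$. Let $\psi=\dot f\cos\theta$ be the normal component of this variation. It equals $1$ at the neck.

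**Proposition 5.3.** *If $\dot{\mathcal L}_\rho(a)=0$, then $\psi>0$, $a<\sqrt m$ and $\ddot{\mathcal L}_\rho(a)<0$.*

*Proof.* The slopes $\beta_\pm$ are fixed positive multiples of $\mathcal L_\rho$, so $\dot\beta_\pm=0$. We analyse the right branch; the left one is treated by reflection.

*The first variation.* By Proposition 3.1, $v=\dot u$ tends to $0$. By Remark 2.4 it has no zero. So $\psi>0$ and $v<0$.

Put $\mathcal W(v_1,v_2)=w\sin^2\theta\,(v_1v_2'-v_2v_1')$, which is constant on pairs of solutions of (2.3). With $v_b$ as in Proposition 3.2, reduction of order gives
$$v=\mathcal W(v,v_b)\;v_b\int_s^\infty\frac{ds}{w\sin^2\theta\;v_b^2}.$$
Hence $\mathcal W(v,v_b)<0$. Since $v_b$ and $w'/w$ grow linearly and $\sin\theta$ has a positive limit, we also get
$$v=O(r^{-2}w^{-1}),\qquad v'=O(r^{-1}w^{-1}).$$

Let $\zeta$ be any function with $\zeta=\lambda r+O(r^{-1})$ and $\zeta'=O(1)$. Subtracting $\lambda v_b/\partial_b\beta$ from $\zeta$ shows that
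$$\lim_{s\to\infty}\mathcal W(v,\zeta)=-c_+\lambda,\qquad\text{where }c_+=-\frac{\mathcal W(v,v_b)}{\partial_b\beta}>0. \tag{5.4}$$
The left branch gives a constant $c_->0$ in the same way.

The Jacobi field $J=w\psi$ is positive, and both $J$ and $J_\sigma$ tend to $0$ at the two ends. So $J$ is not convex, and $K>0$ somewhere. This means that $a<\sqrt m$.

*The second variation.* Let $J_2$ be as in Lemma 2.7. The Fermi coordinate $h$ satisfies $dh=w\langle\nu,\cdot\rangle$ along the curve, and its $\tilde g$-Hessian vanishes there. Differentiating $h(u(r),r)$ twice with respect to $a$, at fixed $r$, therefore gives
$$J_2+2v\cos\theta\,J'=-w\sin\theta\;\ddot u+wv^2\langle\tilde\nabla_{\partial_x}\partial_x,\nu\rangle.$$
The Christoffel symbols of $\tilde g$ and their derivatives are $O(r)$ along the curve. So $J_2=-w\sin\theta\,(\ddot u+e)$, where $e$ and $e'$ are bounded by $w^{-2}$ times a power of $r$.

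By (5.4) and Proposition 3.1,
$$J(J_2)_\sigma-J_2J_\sigma=\mathcal W(v,\ddot u+e)\longrightarrow-c_+\ddot\beta_+\quad\text{as }s\to\infty.$$
Reflection reverses $\sigma$, so the limit as $s\to-\infty$ is $c_-\ddot\beta_-$. By Lemma 2.7 the $\sigma$-derivative of the left-hand side is $-K_\nu J^3$. Proposition 4.6 now yields
$$c_+\ddot\beta_++c_-\ddot\beta_-=\int K_\nu J^3\,d\sigma<-2c\int KJ^3\,d\sigma=2c\int J^2J_{\sigma\sigma}\,d\sigma=-4c\int JJ_\sigma^2\,d\sigma<0.$$
All these integrals converge, by (2.6) and the decay of $v$. The left-hand side is a positive multiple of $\ddot{\mathcal L}_\rho$. ∎

**Remark 5.5.** At a critical point, the Wronskian of $J$ with the Jacobi field of any variation of $(b,a)$ is constant. By (5.4), the induced variations of the slopes therefore satisfy $c_+\,\delta\beta_++c_-\,\delta\beta_-=0$.

*Proof of Theorem B.* By Lemma 5.2, $\mathcal L_\rho$ attains a maximum. By Proposition 5.3 every critical point is a nondegenerate local maximum and is less than $\sqrt m$. Two such points would have a local minimum between them. ∎

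### 5.3 The Morse index

**Proposition 5.6.** *For $a\ge a_*$ we have $\dot f>0$, and the expander is stable. For $a<a_*$ it has index one.*

*Proof.* The function $\psi$ lies in the kernel of the stability operator
$$L=\Delta+\tfrac12X\cdot\nabla+|\mathrm{II}|^2-\tfrac12.$$
For $a\neq a_*$, Proposition 3.1 shows that $\psi$ has the sign of $-\dot{\mathcal L}_\rho$ near both ends. It is positive at the neck, and by Remark 2.4 it has at most one zero on each branch. Such a zero is simple.

So $\psi>0$ for $a>a_*$, and also for $a=a_*$ by Proposition 5.3. A positive Jacobi field implies stability. For $a<a_*$ the function $\psi$ has a compact nodal domain, so the expander is unstable.

It remains to bound the index. Every component of the unit normal is an eigenfunction of $L$ with eigenvalue $-\frac12$. Thus
$$L\sin\theta=-\tfrac12\sin\theta,\qquad (L-mr^{-2})\cos\theta=-\tfrac12\cos\theta.$$
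The second variation splits into invariant functions and functions with mean zero on each orbit. It is nonnegative on the latter, because $\cos\theta>0$ and the first nonzero eigenvalue of $S^m$ is $m$.

An invariant function that vanishes at the neck can be written as $v\sin\theta$. Its second variation is a positive multiple of $\int(v'^2+\frac12v^2)\,w\sin^2\theta\,ds$. So the second variation is nonnegative on a subspace of codimension one. ∎

### 5.4 The critical cones

*Proof of Theorem A.* Put $\ell_*(\rho)=\mathcal L_\rho(a_*)$. This is smooth because the maximum is nondegenerate. The count and the indices follow from Corollary 3.4, Lemma 5.1, Theorem B and Proposition 5.6.

The critical cones form a regular curve parametrised by $\rho$. By Remark 5.5 its tangent has finite negative slope everywhere, so it is a decreasing graph.

The upper bound for $\ell_*$ is Corollary 4.4(2). To see that it is asymptotically sharp, integrate $\int g\,d\theta$ by parts on each branch:
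$$\mathcal L_\rho(a)=\pi g(a)+\int_a^\infty(\varphi_++\varphi_-)\,g_r\,dr.$$
Take $a=\sqrt m$ and write $r=\lambda\sqrt m$. Then $-g_r\,dr/g(\sqrt m)$ is a probability measure on $\{\lambda>1\}$ that does not depend on $m$. By Corollary 4.4(3), $\varphi_\pm\to0$ as $m\to\infty$ for each fixed $\lambda>1$, uniformly in $\rho$. Dominated convergence gives $\mathcal L_\rho(\sqrt m)/(\pi g(\sqrt m))\to1$. ∎

## 6. Smooth flows out of a double cone

Let $\Sigma_t$ be a smooth flow out of $C$. It is rotationally invariant by Chen's theorem. In this section $c$ denotes constants that depend only on $C$. Comparison with shrinking spheres in the complement of $C$, including large spheres tangent to $C$, gives
$$\operatorname{dist}(X,C)\le\frac{ct}{\sqrt t+|X|}\qquad\text{for }X\in\Sigma_t. \tag{6.1}$$

We use the *Sturmian theorem* ([A1, AAG], and [CP] for points on the axis). Suppose that two smooth rotationally invariant flows have no common component and meet only within a fixed compact set. Then the number of intersections of their profile curves is non-increasing in time. Moreover, a tangency away from the axis is immediately preceded by at least two intersections.

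### 6.1 Connected flows are ordered

**Lemma 6.2.** *Either $\Sigma_t=\sqrt t\,D$, or $\Sigma_t$ is generated by an entire graph $r=f(x,t)>0$.*

*Proof.* Each hyperplane $x=x_0\ne0$ is a static flow, and it meets the profile exactly once for small $t$. It therefore meets it at most once at all times. Away from the axis the intersection is transverse, so it can disappear only by reaching the axis. By (6.1), the part of the profile in $|x|>c\sqrt t$ thus consists of two graphs over half-lines.

A compact component would lie in a ball of radius $c\sqrt t$ for every $t$, and so would vanish in arbitrarily short time. Hence $\Sigma_t$ is a pair of discs or an annulus.

In the first case, (6.1) and the avoidance principle trap each disc between the translates of $\sqrt t\,D_+$ or $\sqrt t\,D_-$ by $\pm\delta$ along the axis. As $\delta>0$ is arbitrary, $\Sigma_t=\sqrt t\,D$.

In the second case $x$ is monotone along the profile, so $\cos\theta\ge0$. This function satisfies $(\partial_t-\Delta)\cos\theta=(|\mathrm{II}|^2-mr^{-2})\cos\theta$, so it is positive by the strong maximum principle. ∎

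A connected flow thus solves $f_t=f_{xx}/(1+f_x^2)-m/f$. Let $r=f_C(x)$ be the profile of $C$.

**Proposition 6.3.** *Two connected smooth flows $f,\bar f$ out of $C$ either coincide or are strictly ordered throughout their common lifetime.*

*Proof.* For $\delta\ne0$ put $d_\delta(x,t)=f(x,t)-\bar f(x-\delta,t)$. The function $f_C(x)-f_C(x-\delta)$ has a single zero, which is simple and lies strictly between $0$ and $\delta$. So $d_\delta$ has exactly one zero for small $t$. By (6.1) its zeros stay in a compact set, and hence it has at most one at all times.

By its behaviour at infinity, $d_\delta$ passes from negative to positive if $\delta>0$, and from positive to negative if $\delta<0$. Letting $\delta\to0$ from both sides shows that $f-\bar f$ cannot take both signs at any fixed time.

The difference $f-\bar f$ tends to $0$ as $|x|\to\infty$, so the maximum principle preserves a weak ordering forward in time. If the two flows touch, the strong maximum principle makes them equal at all earlier times, and hence at all times. ∎

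### 6.2 The rescaled flow

The function $\hat f(x,\tau)=e^{-\tau/2}f(e^{\tau/2}x,e^\tau)$ satisfies $|\hat f-f_C|\le c/(1+|x|)$ and
$$\hat f_\tau=\frac{\hat f_{xx}}{1+\hat f_x^2}-\mu(\hat f)+\tfrac12x\hat f_x. \tag{6.4}$$
Parabolic rescaling becomes translation in $\tau$, and the stationary solutions are the expanders.

**Remark 6.5.** Solutions of (6.4) with $|\hat f-f_C|$ bounded and $\hat f$ bounded away from $0$ satisfy uniform interior estimates of all orders. Indeed, near $y_2=\dots=y_n=0$ the hypersurface contains the graphical mean curvature flow $y_1=(f^2-y_2^2-\dots-y_n^2)^{1/2}$. For such a flow all interior derivatives are bounded in terms of the oscillation of the height [EH2, CM].

**Lemma 6.6.** *If a connected smooth flow out of $C$ is not self-similar, then $\hat f_\tau$ never vanishes. As $\tau\to-\infty$, $\hat f$ converges uniformly to a connected expander asymptotic to $C$.*

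*Proof.* Apply Proposition 6.3 to $\hat f$ and its small translates in $\tau$. It shows that $\hat f_\tau\ge0$ everywhere or $\hat f_\tau\le0$ everywhere. The inequality is strict by the strong maximum principle and forward uniqueness.

By Remark 6.5 it remains to bound $\hat f$ away from $0$ as $\tau\to-\infty$. This is immediate if $\hat f_\tau<0$, so suppose that $\hat f_\tau>0$ and fix $\tau$.

By (6.4), every critical point of $\hat f$ has $\hat f_{xx}>\mu$. So the profile has a single neck $(b,a)$, with curvature greater than $\mu(a)$. Its right branch $x=\hat u(r)$ satisfies (2.2) with $<$ in place of equality.

Put $d=u(\cdot\,;b,a)-\hat u$. The inequality between the curvatures at the neck gives $d>0$ and $d_r>0$ for $r$ slightly larger than $a$. At a first zero of $d_r$ we would have $d_{rr}>\frac12(1+u_r^2)\,d>0$, which is impossible. Hence $d>0$, and $\beta(b,a)\ge\beta_+$. Similarly $\beta(-b,a)\ge\beta_-$.

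So $\gamma_{b,a}$ is admissible, with total slope at least that of $C$. Lemma 5.2 bounds $a$ from below, independently of $\tau$. ∎

### 6.3 Proof of Theorem C

For a narrow cone the theorem follows from Lemmas 6.2 and 6.6 and Theorem A. Otherwise, let $a_1\le a_*\le a_2$ be the solutions of $\mathcal L_\rho(a)=\ell$. They are equal exactly when $C$ is critical.

*Uniqueness.* By Proposition 5.6, $f_a$ is strictly increasing in $a$ for $a\ge a_*$. Distinct members of this family have different slopes, so they diverge from each other at infinity.

Suppose that $\hat f\to f_{a_2}$ as $\tau\to-\infty$. For each $a>a_2$ we then have $\hat f<f_a$ for very negative $\tau$, and hence for all $\tau$. So $\hat f\le f_{a_2}$. If $C$ is wide, the barriers $f_a$ with $a_*\le a<a_2$ also give $\hat f\ge f_{a_2}$.

A flow that is not self-similar therefore leaves $f_{a_1}$. It does so upwards or downwards if $C$ is wide, and downwards if $C$ is critical. Two flows that leave on the same side can be translated in $\tau$ so that they agree at $x=0$ at some time. They then coincide by Proposition 6.3.

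*Existence.* This is a version of the constructions in [C2, BCW], arranged to cover the critical case too.

For $a$ slightly less than $a_1$, solve (6.4) with the Lipschitz initial data $\min(f_a,f_{a_1})$. Since $\mathcal L_\rho(a)<\ell$, these data equal $f_{a_1}$ outside a compact set. By Proposition 3.1 they converge uniformly to $f_{a_1}$ as $a\to a_1$. The solution exists for as long as its minimum stays positive. Comparison with spheres bounds $|\hat f-f_C|$ independently of $a$ and $\tau$.

The solution is non-increasing in $\tau$, because its initial value is a minimum of stationary solutions. Its minimum must reach $a_1/2$ at some time $\tau_a$. Otherwise, by Remark 6.5, it would converge to an expander asymptotic to $C$ with neck radius less than $a_1$. By continuous dependence, $\tau_a\to\infty$ as $a\to a_1$.

Translate $\tau_a$ to $0$ and pass to a subsequential limit. This gives a solution $\hat f\le f_{a_1}$, defined for all $\tau\le0$, with minimum $a_1/2$ at $\tau=0$. It is not stationary. The corresponding flow has bounded gradient and satisfies $|f-f_C|\le c\sqrt t$. By parabolic regularity it is a smooth flow out of $C$.

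If $C$ is wide, start instead from $\max(f_a,f_{a_1})$ with $a$ slightly greater than $a_1$. These solutions increase to an expander different from $f_{a_1}$, which must be $f_{a_2}$. Translate them so that $\hat f(0,0)=\frac12(f_{a_1}(0)+f_{a_2}(0))$, and pass to the limit as before. This gives the flow that leaves $f_{a_1}$ upwards. ∎
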